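\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,tikz-cd}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\sH}{\mathscr H}
\newcommand{\hh}{\mathsf h}
\newcommand{\ee}{\mathbf e}
\newcommand{\ii}{\mathrm i}
\newcommand{\bs}{\mathbf s}
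\newcommand{\op}[1]{\operatorname{#1}}
\DeclareMathOperator{\Att}{Att}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}

\title[Integral kernels and quantum correspondences]{Integral Kernels and Quantum Correspondences for Gauged Linear Sigma Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that any two orbifold phases of a Calabi--Yau gauged linear sigma model have the same quasimap quantum $D$-module after analytic continuation. The gauge group is any reductive group, the potential is arbitrary, and all sectors are included. The identification preserves the pairing and is induced by an integral transform whose $K$-theoretic kernel does not depend on the potential. For connected or abelian groups it preserves the integral structures. This extends Shoemaker's LG/CY correspondence for the narrow sectors of Fermat polynomials.
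\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Sh}, Shoemaker deduced a form of the Landau--Ginzburg/Calabi--Yau (LG/CY) correspondence from the crepant transformation conjecture. His theorem starts from a Fermat polynomial of Calabi--Yau type and a group of diagonal symmetries of determinant one. After analytic continuation, it identifies the narrow quantum $D$-module of the singularity with the ambient quantum $D$-module of the hypersurface, by a map which comes from Orlov's equivalence. The two sides are the phases of a gauged linear sigma model (GLSM) with a one-dimensional gauge group. Physics predicts such a correspondence for every Calabi--Yau GLSM \cite{Wi,HHP}. We prove it in genus zero, for all orbifold phases.

Let $G\le GL(V)$ be a reductive group whose identity component lies in $SL(V)$, and let $X_0=\op{Spec}\CC[V]^G$. A \emph{phase} is a nonempty GIT quotient $\cX=[V^{ss}/G]$ without strictly semistable points. Given a potential $w$, two-pointed quasimaps define a quantum $D$-module $QDM(\cX,w)$ on the full state space. Its base is a large radius region in the K\"ahler parameter space $\widehat G_\CC=\Hom(G,\CC^*)\otimes\CC$. Matrix factorizations have classes in a group $K(\cX,w)$, and the Gamma class turns these into flat sections $\bs$. We construct the following square.
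\begin{equation}\label{e:square}
\begin{tikzcd}[column sep=large]
K(\cX_+,w)_\QQ\ar[r,"\Phi_{\cP_\gamma}"]\ar[d,"\bs"']&K(\cX_-,w)_\QQ\ar[d,"\bs"]\\
QDM(\cX_+,w)\ar[r,"\Theta_\gamma"]&QDM(\cX_-,w)
\end{tikzcd}
\end{equation}

\begin{theorem}[Theorem~\ref{t:main}]\label{t:1}
Let $\cX_+$ and $\cX_-$ be any two phases. There is a hypersurface $\Delta\subset\widehat G_\CC$ such that each path $\gamma$ in its complement, from one large radius region to the other, admits a class $\cP_\gamma\in K_0(\cX_+\times_{X_0}\cX_-)_\QQ$ with the following property. For every potential $w$, the $D$-module $QDM(\cX_+,w)$ continues meromorphically along $\gamma$ and becomes gauge equivalent to $QDM(\cX_-,w)$. The gauge transformation $\Theta_\gamma$ is polynomial in $z$, preserves the pairing, and makes \eqref{e:square} commute.

If $G$ is generated by its identity component and its center, for example if it is connected or abelian, then $\cP_\gamma$ can be chosen with integer coefficients, and $\Theta_\gamma$ identifies the integral structures.
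\end{theorem}

Two further results put this in the shape of the classical correspondence.

\begin{theorem}[Theorem~\ref{t:windows} and Theorem~\ref{t:QSD}]
For abelian wall crossings and for quasi-symmetric representations of connected groups, $\Theta_\gamma$ is induced by the window equivalence determined by $\op{Im}\gamma$. In a geometric phase with critical locus $\cZ$, the module $QDM(\cX,w)$ is the quasimap quantum $D$-module of $\cZ$ on all of $H^*_{\op{CR}}(\cZ)$.
\end{theorem}

In particular, the Fermat, convexity and determinant hypotheses of \cite{Sh} can be dropped, as can the restriction to narrow and ambient classes. The hypersurface may be replaced by a complete intersection of any multidegree (Example~\ref{ex:ci}).

The scope of Theorem~\ref{t:1} is as follows. We use $0^+$-stability, the only one available in a general phase, and we work over $\widehat G_\CC$; for the extra formal variables of \cite{Sh} see Remark~\ref{r:big}. Broad invariants are defined by convolution. Outside geometric phases we do not compare them with other constructions, such as \cite{FK}. Finally, $\cP_\gamma$ is a $K$-theory class, and we do not lift it to a derived equivalence in general.

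\subsection{From narrow classes to kernels}

The argument of \cite{Sh} forgets the potential by passing to compactly supported classes, which loses the broad sectors. We forget the potential in another way. Every operator in the theory is a \emph{kernel}, that is, a homology class on a fiber product over $X_0$. An identity between kernels does not mention $w$, and it implies the corresponding identity on the state space of every $w$.

The proof has three steps. First, the $I$-functions of all phases satisfy the same difference relations. Together with Kirwan surjectivity, these give a single differential equation with rational coefficients, and hence the analytic continuation (Section~\ref{s:cont}). Second, for a torus, an equivariant kernel is determined by its action on cohomology. This lets us read off integrality and the pairing from the monodromy of GKZ systems (Section~\ref{s:toric}). Third, we compare $G$ with its maximal torus (Section~\ref{s:main}). We allow $\widehat G_\CC$ to lie inside the toric discriminant, so no genericity for the torus is needed.

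\subsection{Connections to other work}

The genus zero LG/CY correspondence for hypersurfaces was developed in \cite{ChR,CIR,LPS,Sh}. Complete intersections of equal degrees are treated in \cite{ClRo}, and the relation to derived equivalences for two cubics in \cite{Zhao}. The closest general result is due to Aleshkin--Liu \cite{AL}, who prove wall crossing for central charges of abelian GLSMs. Without a potential, the crepant transformation conjecture with integral transforms is known for toric wall crossings \cite{BH,CIJ} and for Grassmann flops \cite{PSW,LSW}. Gonz\'alez--Woodward \cite{GW} compare graph potentials under general variations of GIT. For the physics of nonabelian windows see \cite{EHKR}.

Several ideas are borrowed. Quantum multiplication on critical cohomology is defined by convolution in \cite{COZZ}. The reduction of two-point GLSM invariants to quasimaps is in \cite{Sh2}, and the vanishing used in Section~\ref{s:QSD} was observed in \cite{HS}. Proposition~\ref{p:abel} follows \cite{BCK,We}. Our difference relations are modeled on shift operators \cite{Ir2,Te}, and Lemma~\ref{l:toric}(1) on the faithfulness theorems of \cite{Gi,BL}. The use of the positive real cycle comes from \cite{Ir}; see also \cite{AL,Han}. The Euler pairing is related to GKZ duality in \cite{BHan}.

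\section{Setup}

Let $V=\CC^n$ and let $G\le GL(V)$ be reductive. We always impose the \emph{Calabi--Yau condition} $G^0\le SL(V)$. Write $\widehat G$ for the character group, and identify characters with first Chern classes.

\begin{definition}
A \emph{phase} is a stack $\cX=[V^{ss}/G]$ given by a character $\theta$ with $V^{ss}=V^s\neq\emptyset$. A \emph{potential} is a $G$-invariant polynomial $w$ which is homogeneous of positive degree for a linear action of a torus $\CC^*_R$ commuting with $G$.
\end{definition}

Here $x$ is stable if $\theta\cdot\nu>0$ for every nonzero cocharacter $\nu$ such that $\lim_{s\to0}\nu(s)x$ exists. A phase is a smooth Deligne--Mumford stack, proper over $X_0$. Its inertia stack $I\cX$ is the union of the sectors $\cX_g=[(V^g\cap V^{ss})/G^g]$, where $G^g$ is the centralizer of $g$. As in \cite{FJR}, the \emph{state space} is
\[\cH(\cX,w):=H^*(I\cX,\{\op{Re}w>0\};\CC).\]
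We write $\deg_0$ for the cohomological degree. \emph{Degree} means $\Gr=\frac12\deg_0+\op{age}$, where the age of $g$ is its age on $V$ minus its age on $\op{Lie}G$.

\begin{assumption}\label{a:center}
Until Section~\ref{ss:disc}, $G$ is generated by $G^0$ and its center.
\end{assumption}

Let $T\le B$ be generated by the center together with, respectively, a maximal torus and a Borel subgroup of $G^0$. Every element of finite order is conjugate into $T$. Let $\mathsf R$ be the set of weights of $\op{Lie}G/\op{Lie}B$, and let $\varrho$ be half their sum. Choose coordinates so that $T\le\TT:=(\CC^*)^n$, with weights $u_1,\dots,u_n$. A rational cocharacter $d\in\mathfrak t_\QQ$ is a vector $(d_1,\dots,d_n)$ with $\sum d_i=0$. Put $\ee(d)=\exp(2\pi\ii d)$.

Elements $g\in T$ will always have finite order. For a character $\lambda$ define $a_\lambda(g)\in[0,1)$ by $\lambda(g)=\ee(a_\lambda(g))$, and set
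\[a_i=a_{u_i},\qquad \mathsf n(g)=\sum_{\alpha\in\mathsf R}a_{-\alpha}(g).\]
We denote by $V^{g,d}\subset V^{g,d\ge0}\subset V^g$ the subspaces on which $d$ has zero and nonnegative weights.

\section{Kernels}

\subsection{Sheaves on the affine quotient}

Let $\cF$ be a bounded, semialgebraically constructible complex on $X_0$. For a smooth quotient stack $\pi\colon\cY\to X_0$ put
\[\hh(\cY):=\Hom^*(\cF,R\pi_*\CC).\]
This graded space is bounded below and finite-dimensional in each degree. It is finite-dimensional if $\cY$ is Deligne--Mumford. It has pullbacks, proper pushforwards, Gysin sequences, homotopy invariance and an action of Chern classes. All of these come from morphisms of the complexes $R\pi_*\CC$, so they are natural in $\cF$. The same is true of all operators constructed below. If $\cF$ is the constant sheaf on $\{\op{Re}w\le0\}$, then $\hh(I\cX)=\cH(\cX,w)$.

\begin{definition}
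Let $\sH=R\pi_*\CC_{I\cX}$. A \emph{kernel} from $\cX_+$ to $\cX_-$ is an element of
\[\Hom^*(\sH_+,\sH_-)=H^{BM}_*(I\cX_+\times_{X_0}I\cX_-).\]
\end{definition}

Under this identification, composition is convolution \cite[\S8.6]{CG}. A kernel acts on $\hh(I\cX_+)$ for every $\cF$. We only use kernels whose components have even cohomological degree and integer degree. Poincar\'e duality, composed with the involution $\op{inv}$ of $I\cX$, makes $\sH$ self-dual, so kernels have transposes. If $C$ has components $C_k$ of degree $k$, put $C^\dagger=\sum(-1)^kC_k^{\op{t}}$.

Suppose the critical locus of $w$ on $\cX$ is proper. Then $\cH(\cX,w)$ is the cohomology of the compactly supported complex of vanishing cycles of $\sH$. Its pairing $\langle-,-\rangle$ is induced by the self-duality of $\sH$, after $w$ is rotated to $-w$ by $\CC^*_R$. This rotation commutes with kernels because $\CC^*_R$ is connected. So the adjoint of a kernel is its transpose.

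\subsection{Kirwan surjectivity}

For $g\in T$ put $\hh_g=\hh([V^g/T])=\hh([V^g/B^g])$, graded by $\frac12\deg_0+\sum a_i(g)$. Pushforward along the flag bundle and restriction give maps
\[\hh_g\xrightarrow{\ p_*\ }\hh([V^g/G^g])\xrightarrow{\ \kappa\ }\hh(\cX_g).\]
The map $p_*$ lowers degrees by $|\mathsf R|$. A different Borel subgroup containing $T$ changes $p_*$ by a factor $-1$ for each reversed root. Define
\[\Att_\nu\colon\hh([V^{g,\nu}/T])\to\hh_g\]
by pulling back to $V^{g,\nu\ge0}$ and pushing forward to $V^g$.

\begin{lemma}\label{l:kirwan}
The maps $p_*$ and $\kappa$ are surjective, and $\ker\kappa$ is spanned by classes $p_*\Att_\nu b$ with $\theta\cdot\nu<0$. The same holds equivariantly for a commuting torus.
\end{lemma}

\begin{proof}
The fiber $G^g/B^g$ has nonzero Euler characteristic, so $p_*$ is onto. For $\kappa$ we use the argument of Atiyah--Bott and Kirwan. The set $V^g\cap V^{ss}$ is the semistable locus for $G^g$, and its complement has a Kempf--Ness stratification \cite{Ki,Ho}. A stratum comes with a cocharacter $\nu$ satisfying $\theta\cdot\nu<0$, and a parabolic subgroup $Q$ with Levi factor $L$. It retracts over $X_0$ onto $[Z/L]$, where $Z\subset V^{g,\nu}$ is the semistable locus of a character of $L$.

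Since $\nu$ acts trivially on $Z$, the space $\hh([Z/L])$ consists of polynomials in $\theta$ with coefficients in $\hh([Z/(L/\nu)])$. The Euler class of the normal bundle is a polynomial in $\theta$ whose leading coefficient is a nonzero number, so it acts injectively. The Gysin sequences therefore break into short exact sequences. Thus $\kappa$ is onto, and its kernel is filtered by the spaces $\hh([Z/L])$.

By the same surjectivity for $L$, each class on $[Z/L]$ comes from some $b\in\hh([V^{g,\nu}/T])$. The proper map $[V^{g,\nu\ge0}/Q]\to[V^g/G^g]$ has image the closure of the stratum and is an isomorphism over the stratum. So $\pm p_*\Att_\nu b$ lifts the given class to the corresponding step of the filtration.
\end{proof}

\subsection{Chern maps}

Let $K(\cX,w)$ be the Grothendieck group of bounded complexes of vector bundles which are exact off $w^{-1}(0)$. A matrix factorization $E_{-1}\rightleftarrows E_0$ gives the class of $E_{-1}\to E_0$, as in \cite{BvS}. The localized orbifold Chern character maps $K(\cX,w)$ to $\cH(\cX,w)$. Following \cite{Ir}, put
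\[\Psi(E)=\widehat\Gamma\cdot(2\pi\ii)^{\deg_0/2}\op{inv}^*\op{ch}(E),\qquad
\widehat\Gamma|_{\cX_g}=\frac{\prod_i\Gamma(1-a_i(g)+u_i)}{\prod_{\alpha\in\pm\mathsf R}\Gamma(1-a_\alpha(g)+\alpha)}.\]
A class $\cP$ in the Grothendieck group $K_0(\cX_+\times_{X_0}\cX_-)$ of coherent sheaves defines an integral transform $\Phi_\cP\colon K(\cX_+,w)\to K(\cX_-,w)$. Riemann--Roch \cite{To} assigns to $\cP$ a kernel $[\cP]$, compatibly with convolution, such that $[\cP]\circ\Psi=\Psi\circ\Phi_\cP$.

The stacks $[V^{ss}/T]$ and $[V^{ss}/B]$ have the same $K$-theory. Let $\Ind$ denote pushforward from the latter to $\cX$. It is left inverse to pullback. Its counterpart in cohomology is
\[\pr(b):=e^{\pi\ii\mathsf n(g)}\,\kappa\,p_*(e^{2\pi\ii\varrho}\,b),\qquad b\in\hh_g,\]
which depends only on the restriction of $b$ to $V^{ss}$. Indeed,
\begin{equation}\label{e:ind}
\Psi\circ\Ind=(2\pi\ii)^{-|\mathsf R|}\pr\circ\,\Psi .
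\end{equation}
To see this, use the reflection formula in the form
\begin{equation}\label{e:refl}
(1-e^{-2\pi\ii x})\,\Gamma(x)\Gamma(1-x)=2\pi\ii\,e^{-\pi\ii x}.
\end{equation}
In Riemann--Roch for the flag bundle, the Todd and Gamma classes together contribute the inverse of the left side at $x=a_{-\alpha}(g)+\alpha$, for each $\alpha\in\mathsf R$. This proves \eqref{e:ind}, also with supports and for classes on $\cX_+\times_{X_0}[V^{ss}/T]$.

\subsection{Toric kernels}

Let $\cY_\pm$ be phases for $T$. The affine quotient $Y_0$ of $V$ by $T$ is a toric variety with torus $D=\TT/T$. We use $D$-equivariant kernels over $Y_0$, completed with respect to degree.

\begin{lemma}\label{l:toric}
\textup{(1)} An equivariant kernel is determined by the map it induces from $H^*_D(I\cY_+)$ to $H^*_D(I\cY_-)$.

\textup{(2)} Let $U$ be an equivariant kernel and let $\Phi\colon K_D(\cY_+)\to K_D(\cY_-)$ be an $R(D)$-linear map with $U\Psi=\Psi\Phi$. Then $U=[\cP]$ for some $\cP\in K_0^D(\cY_+\times_{Y_0}\cY_-)$.
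\end{lemma}

\begin{proof}
Let $O\subset Y_0$ be an orbit, with stabilizer $D_O$ and smallest invariant open neighborhood $\cU_O$. Working $D$-equivariantly over $\cU_O$ is the same as working $D_O$-equivariantly on slices $\cY'_\pm$. These are smooth toric stacks, proper over an affine toric variety with a fixed point. Let $Z_\pm$ be the fibers over that point.

A general contracting cocharacter divides $\cY'_\pm$ into attracting cells and $Z_\pm$ into repelling cells. The pairing between classes on their closures is block triangular with invertible diagonal blocks. Hence $K_{D_O}(\cY'_\pm)$ and $K_0^{D_O}(Z_\pm)$ are dual free $R(D_O)$-modules. Likewise $H^*_{D_O}(I\cY'_\pm)$ and $H_*^{BM,D_O}(IZ_\pm)$ are dual free modules, and by localization the second injects into the first. Restriction from $\cY_\pm$ to $\cY_\pm'$ is onto in both theories.

We argue by induction on invariant open sets $\cU\subset Y_0$, adding at each step an orbit $O$ such that $\cU\cup O$ is open.

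(1) Let $C$ act by zero and vanish over $\cU$. Over $\cU\cup O$ it is pushed forward from a class over $O$, that is, from an element of
\[H_*^{BM,D_O}(IZ_+\times IZ_-)=\Hom\big(H^*_{D_O}(I\cY'_+),H_*^{BM,D_O}(IZ_-)\big).\]
Since $C$ acts by zero over $\cU_O$, this element is zero.

(2) The ring $K_D(\cY_\pm|_\cU)$ is the ring of functions on a union of coordinate subtori of $\TT$. So $\Psi$ is injective on it, and a class is zero if it is zero on each member of an invariant open cover. Since $U$ acts over $\cU$, the map $\Phi$ descends to every $\cU$. Suppose that $\Phi-\Phi_\cP$ is zero over $\cU$. Over $\cU_O$ it then takes values in the image of $K_0^{D_O}(Z_-)$. By freeness and duality it is given by an element of $K_0^{D_O}(Z_+)\otimes K_0^{D_O}(Z_-)$, and thus by a class on the fiber product over $O$. Extend this class over $\overline O$ and add it to $\cP$. Now $\Phi-\Phi_\cP$ is zero over $\cU\cup O$. In the end $\Phi=\Phi_\cP$, and (1) gives $U=[\cP]$.
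\end{proof}

\section{Enumerative invariants}

\subsection{Two-point invariants}

For a nonzero $d\in\Hom(\widehat G,\QQ)$ let $Q_d(\cX)$ be the moduli stack of $0^+$-stable quasimaps of genus zero and degree $d$ with two markings. It is proper over $X_0$ and has a virtual class \cite[Theorem~2.7]{CCK}. We use the usual conventions for gerbe markings, and we compose evaluation at the output marking with $\op{inv}$. Since a quasimap is constant in $X_0$, we obtain kernels
\[C_{d,k}:=(\ev_1,\ev_2)_*\big(\psi_1^k\cap[Q_d(\cX)]^{vir}\big).\]
By the Calabi--Yau condition, $C_{d,k}$ has degree $k+1$.

The source curves are chains, on which $\omega_{\log}$ is trivial. So $Q_d(\cX)$ is also the moduli stack of LG quasimaps of \cite{FJR}. The two-point invariants of $(\cX,w)$ are, by definition, the matrix entries of $C_{d,k}$ on $\cH(\cX,w)$. On classes of compact type they agree with the GLSM invariants of \cite{Sh2}, by Theorem~1.1 there. For $t\in\widehat G_\CC$ put
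\[L(t,z):=\Big(1+\sum_{d\ne0}\sum_{k\ge0}e^{t\cdot d}\frac{C_{d,k}}{(-z)^{k+1}}\Big)e^{-t/z}.\]

\subsection{$I$-functions}

Let $M=\bigoplus_{(g)}\hh([V^g/G^g])$, summed over all conjugacy classes of finite order. This space does not depend on the phase, and $\kappa$ maps it onto $\hh(I\cX)$.

Let $g$ have order $r$. The graph space $QG_{g,d}$ parametrizes quasimaps of degree $d$ from the following curves: a parametrized $\mathbb P^1$ with a $\mu_r$-point at $0$, followed at $\infty$ by a possibly empty chain of components of positive degree, ending in a marking. The monodromy at $0$ is $g$, and $0$ may be a base point. The proof of \cite[Theorem~2.7]{CCK} shows that this is a Deligne--Mumford stack, proper over $X_0$, with the usual obstruction theory. Indeed, base points enter that proof through the extension of a bundle and a section across a smooth point of a surface. This extension is unique, so near $0$ it can be made on a $\mu_r$-cover.

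There is an evaluation map $\ev_0$ to $[V^g/G^g]$ and a proper evaluation map $\ev_\infty$ to $I\cX$. Let $\CC^*$ rotate $\mathbb P^1$ with tangent weight $z$ at $0$, and let $F_{g,d}$ be the part of the fixed locus where the chain is empty. For $a\in\hh([V^g/G^g])$ define
\[I(t,z)(a):=e^{t/z}\sum_de^{t\cdot d}\,\ev_{\infty*}\frac{\ev_0^*a\cap[F_{g,d}]^{vir}}{e(N^{vir})}.\]

\begin{proposition}\label{p:fact}
The coefficient of each $e^{t\cdot d}$ in $P:=L\circ I$ is polynomial in $z$. For $d=0$ it is $\kappa$.
\end{proposition}

\begin{proof}
The remaining fixed loci are $F_{g,d'}\times_{I\cX}Q_{d-d'}(\cX)$, and smoothing the node contributes $1/(-z-\psi_1)$. By virtual localization \cite{GP}, the coefficient in question is $\ev_{\infty*}(\ev_0^*a\cap[QG_{g,d}]^{vir})$. This is defined without inverting $z$.
\end{proof}

The operators $L$, $I$ and $P$ are homogeneous if $z$ has degree one; for instance $L(t,z)=z^{-\Gr}L(t,1)z^{\Gr}$. When $z$ is omitted we mean $z=1$. Then $L-1$ raises degrees, and $P$ does not raise them.

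\subsection{Abelianization}

Suppose that an integral cocharacter $d$ acts trivially on a subspace $V'$. The homomorphism $T\times\CC^*\to T$, $(x,s)\mapsto x\,d(s)$, gives a map $\hh([V'/T])\to\hh([V'/T])[z]$. Let $\tau_{d/m}$ be its value at $z=1/m$. These operators do not raise degrees, and
\[\tau_d\tau_{d'}=\tau_{d+d'},\qquad\tau_d(\lambda b)=(\lambda+\lambda\cdot d)\,\tau_d(b).\]
For $l\in\QQ$ put
\[c(u,l)=\frac{\prod_{l<k<0}(u+k)}{\prod_{0<k\le l}(u+k)},\qquad k\in l+\ZZ,\]
expanded in powers of $u$. For $b\in\hh_g$ and $d\in\mathfrak t_\QQ$ put $g_d=g\,\ee(-d)$, and define an element of the completion of $\hh_{g_d}$ by
\[S_d(b):=\prod_ic\big(u_i,d_i-a_i(g)\big)\cdot\Att_d\tau_d\big(b|_{V^{g,d}}\big).\]
For $t\in\widehat T_\CC$ form the series $I^T(t)(b)=e^t\sum_de^{t\cdot d}S_d(b)$. It does not depend on a phase.

\begin{proposition}\label{p:abel}
For $t\in\widehat G_\CC$ and $b\in\hh_g$,
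\[I(t)(p_*b)=e^{-\pi\ii\mathsf n(g)}\,\pr\big(I^T(t-2\pi\ii\varrho)(b)\big).\]
\end{proposition}

\begin{proof}
By base change we may add a reduction to $B^g$ at $0$, and localize on the resulting flag bundle. At a fixed point, $\CC^*$ acts on the fiber over $0$ through a rational cocharacter of $B^g$, which is conjugate to a unique $d\in\mathfrak t_\QQ$. It acts trivially over $\infty$, because $\cX$ has finite stabilizers. On either affine chart an equivariant bundle is pulled back from the origin. So the bundle is induced from the $T$-bundle of degree $d$ with monodromy $g$ at $0$, and the output sector is $g_d$.

For a character $\lambda$ put $l=\lambda\cdot d-a_\lambda(g)$. The associated line bundle has Chern class $\lambda$ at $\infty$ and $\lambda+(\lambda\cdot d)z$ at $0$. Its cohomology has weights $\lambda+kz$ with $k\in l+\ZZ$, where $0\le k\le l$ for $H^0$ and $l<k<0$ for $H^1$. Hence there are no fixed obstructions, and the fixed component is
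\[[(V^{g_d,d\ge0}\cap V^{ss})/B_d].\]
Here $B_d$ is the preimage of the centralizer of $d$ in $B^g$, taken in the parabolic subgroup of $G^{g_d}$ defined by $d$. Evaluation at $0$ is the projection to $V^{g,d}$, and its equivariant pullback introduces $\tau_d$. The moving cohomology of $V$ gives the factors $c$. So this component contributes $\kappa p_*S_d(b)$, up to the effect of the roots.

For $\alpha\in\mathsf R$ put $l=-\alpha\cdot d-a_{-\alpha}(g)$. Infinitesimal automorphisms of weight $\alpha$ must vanish at $0$. The pair $\pm\alpha$ therefore contributes the inverse of $c(-\alpha,l)\,c(\alpha,-1-l)$. This product is $(-1)^{\lceil l\rceil}$, except that it has the opposite sign when $l$ is a negative integer. The exception occurs exactly when $\alpha$ is a root of $B_d$, so it is cancelled by the passage from $B_d$ to $B^{g_d}$. Finally,
\[\sum_{\alpha\in\mathsf R}\lceil l\rceil=-2\varrho\cdot d-\mathsf n(g)+\mathsf n(g_d).\qedhere\]
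\end{proof}

The term $\pr S_d(b)$ vanishes unless $g_d$ lies in a certain finite set and $d$ attracts a stable point. The second condition confines $d$ to finitely many closed cones, on which $\theta$ is positive away from zero. Let $\sigma\subset\widehat T_\RR$ be the open cone of all elements with this positivity. For $G=T$ it is the GIT chamber. Since $\sum d_i=0$, Stirling's formula bounds the terms exponentially in $|d|$, at a rate independent of $b$. So $\pr I^T(t)(b)$ converges on
\[\widehat\Omega=\{t\in\widehat T_\CC:\ -\op{Re}t\in r\theta+\sigma\},\qquad r\gg0.\]
We call $\Omega=\widehat\Omega\cap\widehat G_\CC$ the \emph{large radius region}. The definition of $S_d$ gives
\begin{equation}\label{e:der}
\partial_\xi I^T(b)=I^T(\xi b)\quad(\xi\in\widehat T_\CC),\qquad\partial_\xi I(a)=I(\xi a)\quad(\xi\in\widehat G_\CC).
\end{equation}

\section{Structures}

\subsection{Quantum $D$-modules}

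For $\xi\in\widehat G_\CC$ put $\xi\bullet_t=\xi+\sum_{d\neq0}(\xi\cdot d)e^{t\cdot d}C_{d,0}$.

\begin{definition}
The module $QDM(\cX,w)$ is the trivial bundle with fiber $\cH(\cX,w)$ over $\Omega\times\CC_z$, with the connection
\[\nabla_\xi=\partial_\xi+z^{-1}\xi\bullet_t,\qquad\nabla_z=\partial_z+z^{-1}\Gr.\]
When the critical locus is proper it carries the pairing $\langle a(-z),b(z)\rangle$.
\end{definition}

Apply Lemma~\ref{l:kirwan} with $\cF=\sH$ and lift the identity, sector by sector. This gives a right inverse $s$ of $\kappa$, of degree zero, which is a morphism of complexes. We call $s$ a \emph{splitting}. The composites $Is$ and $Ps$ are kernels.

\begin{proposition}\label{p:L}
We have $\nabla_\xi L=0$ and $L^\dagger L=1$. The series $L$ and $Ps$ converge on $\Omega$ if $r$ is large, and they are rational functions of $Is$.
\end{proposition}

\begin{proof}
By \eqref{e:der},
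\[(z\partial_\xi L)L^{-1}\circ Ps=z\partial_\xi(Ps)-P\xi s.\]
Since $Ps$ has leading term $1$, Proposition~\ref{p:fact} shows that $(z\partial_\xi L)L^{-1}$ has no negative powers of $z$. By the definition of $L$ it equals $-\xi\bullet_t+O(1/z)$. So $\nabla_\xi L=0$.

The kernel $\xi\bullet_t$ is symmetric, so $L^\dagger L=e^t(1+\sum e^{t\cdot d}N_d)e^{-t}$ is constant. Thus $(\xi\cdot d+\op{ad}\xi)N_d=0$ for all $\xi$. As $\op{ad}\xi$ is nilpotent, $N_d=0$.

Let $\mathcal E$ be the finite-dimensional graded algebra of kernels from $\cX$ to itself. Multiplication $(1+\mathcal E_{>0})\times\mathcal E_{\le0}^\times\to\mathcal E^\times$ is an open immersion, and $Is=L^{-1}\cdot Ps$ is a factorization of this type. The last claims follow, because $e^{-t}Is$ is a convergent series with leading term $1$.
\end{proof}

\subsection{Integral structure}

As in \cite{Ir,Sh}, but omitting a constant factor, we attach to $E\in K(\cX,w)$ the flat section
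\[\bs(E)(t,z):=L(t,z)z^{-\Gr}\Psi(E).\]
The group of these sections is the \emph{integral structure} of $QDM(\cX,w)$.

\section{Quantum Serre duality}\label{s:QSD}

Call $(\cX,w)$ \emph{geometric} if it has the following form. We have $V=V'\oplus E^\vee$ and $V^{ss}=(V')^{ss}\times E^\vee$. The potential is $w=\langle p,f(x)\rangle$ for an equivariant map $f\colon V'\to E$. On $\mathcal B=[(V')^{ss}/G]$, the section $f$ is transverse, with proper zero locus $\cZ$. Let $r=\dim E$, and consider
\[\cZ\xleftarrow{\ q\ }\cX|_\cZ\xrightarrow{\ j\ }\cX.\]
Put $\phi=j_*q^*\colon H^*(I\cZ)\to\cH(\cX,w)$, and let $\bar\phi$ be $e^{\pi\ii\op{age}_E(g^{-1})}\phi$ on the sector $g$.

Quasimaps to $[f^{-1}(0)/G]$, with the obstruction theory given by the equations, define a quantum $D$-module on $H^*_{\op{CR}}(\cZ)$. Suppose $f^{-1}(0)$ is a complete intersection. Then Zhou's theorem \cite{Zh} says that the genus zero quasimap potential is a translate of the Gromov--Witten potential, modulo constant and linear terms. In that case this $D$-module is the pullback of the Gromov--Witten quantum $D$-module by a mirror map.

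\begin{theorem}\label{t:QSD}
The map $\bar\phi$ is an isomorphism which raises degrees by $r$ and multiplies the pairing by $(-1)^r$. It identifies the quantum products of $\cZ$ at $t'=t-\pi\ii c_1(E)$ with those of $(\cX,w)$ at $t$. For $F\in K_0(\cZ)$,
\[\bs\big(j_*q^*(F\otimes\det E)\big)(t,z)=(2\pi\ii/z)^r\,\bar\phi\big(\bs^\cZ(F)(t',z)\big).\]
\end{theorem}

\begin{proof}
The state space is the Borel--Moore homology of $\{\op{Re}w\le0\}$. Away from $I\cZ$ this set is a bundle of closed half-spaces over $I\mathcal B$, so $\phi$ is an isomorphism. The claim on degrees follows from $\dim E^g+\op{age}_E(g)+\op{age}_E(g^{-1})=r$.

We use the following observation. Let $f'$ and $p'$ be sections of a bundle $\mathcal N$ and its dual, with $\langle p',f'\rangle=w$. Choose a Hermitian metric. The segment from $f'$ to the metric dual of $p'$ avoids zero wherever $\op{Re}w>0$. So in cohomology relative to $\{\op{Re}w>0\}$, the localized Euler classes satisfy
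\begin{equation}\label{e:euler}
e(\mathcal N^\vee,p')=(-1)^{\op{rk}\mathcal N}e(\mathcal N,f').
\end{equation}
Taking $\mathcal N=E^g$ shows that $\phi$ multiplies the pairing by $(-1)^{\dim E^g}$. This gives the claim for $\bar\phi$.

Consider a quasimap to $\mathcal B$ with markings $x_1,x_2$. The vector space $H^0(E^\vee(-x_2))$ lies in a fiber of the proper map $\ev_2$ on $Q_d(\cX)$, so it is zero. By Serre duality $H^1(E(-x_1))=0$. Hence the spaces $H^0(E(-x_1))$ form a vector bundle $\mathcal N$ on $Q_d(\mathcal B)$. Let $E_k$ be the invariant part of $E|_{x_k}$. The cohomology of $E$ is an extension of $E_1$ by $\mathcal N$, and that of $E^\vee$ is the complex $E_2^\vee\to\mathcal N^\vee$ dual to restriction. Let $p'$ be the resulting section of $\mathcal N^\vee$ on $\op{tot}(E_2^\vee)$. Functoriality of virtual classes \cite{KKP} gives
\begin{align*}
[Q_d(\cX)]^{vir}&=e(\mathcal N^\vee,p')\cap[\op{tot}(E_2^\vee)]^{vir},\\
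[Q_d(\cZ)]^{vir}&=e(\mathcal N,f)\cap e(E_1,f(x_1))\cap[Q_d(\mathcal B)]^{vir}.
\end{align*}
The insertion $\ev_1^*\phi(a)$ is $\ev_1^*a\cup e(E_1,f(x_1))$. Where $f(x_1)=0$, the section $f$ lies in $\mathcal N$, and $\langle p',f\rangle=w\circ\ev_2$. Apply \eqref{e:euler} there and push forward by $\ev_2$, which is proper on $\op{tot}(E_2^\vee)$. We get
\[C_{d,k}\,\phi=(-1)^{\op{rk}\mathcal N}\phi\,C^\cZ_{d,k}.\]
For input sector $g$ and output sector $g'$, Riemann--Roch gives
\[\op{rk}\mathcal N=c_1(E)\cdot d+\op{age}_E(g^{-1})-\op{age}_E(g'^{-1}).\]
So $C_{d,k}\,\bar\phi=e^{-\pi\ii c_1(E)\cdot d}\,\bar\phi\,C^\cZ_{d,k}$. This identifies the products and shows that $L(t)\,\bar\phi\,e^{\pi\ii c_1(E)}=\bar\phi\,L^\cZ(t')$. Finally, Riemann--Roch for $j$ and \eqref{e:refl}, applied to the Chern roots of $E$, give
\[\Psi\big(j_*q^*(F\otimes\det E)\big)=(2\pi\ii)^r\,\bar\phi\big(e^{\pi\ii c_1(E)}\Psi(F)\big).\qedhere\]
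\end{proof}

\section{Analytic continuation}\label{s:cont}

\subsection{Relations common to all phases}

Call a pair $(g,\nu)$ with $\nu\in\mathfrak t_\QQ$ \emph{elementary} if $V^{g\ee(x\nu)}=V^{g,\nu}$ for $0<x\le1$. Any pair becomes elementary when $\nu$ is scaled down.

\begin{lemma}\label{l:rel}
Let $(g,\nu)$ be elementary and put $g'=g\,\ee(\nu)$. Then $\Att_\nu\colon\hh_{g'}\to\hh_g$ preserves degrees. There is a nonzero constant $k$ such that, in every phase,
\[I(p_*\Att_\nu\tau_\nu b)=k\,e^{-t\cdot\nu}I(p_*b)\qquad(b\in\hh_{g'}).\]
\end{lemma}

\begin{proof}
Put $\epsilon_i=1$ if $a_i(g)=0$ and $\nu_i<0$, and $\epsilon_i=0$ otherwise. Then $a_i(g')=a_i(g)+\nu_i+\epsilon_i$. The first claim follows, since $\sum\nu_i=0$ and $V^{g,\nu\ge0}$ has codimension $\sum\epsilon_i$ in $V^g$.

By Proposition~\ref{p:abel}, it remains to prove $S_d(\Att_\nu\tau_\nu b)=S_{d+\nu}(b)$. Both sides lie in the sector $g_d$. For a coordinate of $V^{g_d}$, the number $d_i+x\nu_i$ is either identically zero or never an integer for $0<x\le1$. So its sign is constant. It follows that both sides are multiples of $\Att_{d+\nu}\tau_{d+\nu}(b|_{V^{g',d}})$. Put $l_i=d_i-a_i(g)$. By the excess intersection formula, the two multipliers are
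\[\prod_ic(u_i,l_i)\prod_{\epsilon_i=1,\ d_i\ne0}(u_i+d_i)\qquad\text{and}\qquad\prod_ic(u_i,l_i-\epsilon_i).\]
They agree, because $c(u,l-1)=(u+l)c(u,l)$ for integers $l\ne0$, and $c(u,-1)=c(u,0)$.
\end{proof}

Let $\mathbb K$ be the field of functions on $\widehat G_\CC$ generated by the $e^{t\cdot\nu}$ with $\nu\in\mathfrak t_\QQ$.

\begin{lemma}\label{l:reduce}
Fix a phase $\cX$ and a splitting $s$. For each $a\in M$ there is $\bar a\in\mathbb K\otimes\hh(I\cX)$ such that the $I$-function of every phase takes the same value on $a$ and on $s\bar a$.
\end{lemma}

\begin{proof}
We compute in $\mathbb K\otimes M$ modulo the relations of Lemma~\ref{l:rel}. Let $\theta$ define $\cX$. Call $g\in T$ a \emph{vertex} if the weights of $V^g$ span $\widehat T_\QQ$. There are finitely many vertices, and they include all $g$ with $\cX_g\neq\emptyset$. Let $M^\circ\subset M$ be the sum of their sectors.

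Suppose $g'$ is not a vertex. Choose $\nu\ne0$ acting trivially on $V^{g'}$, with $\theta\cdot\nu\ge0$. Scale $\nu$ so that the fixed space of $g'\ee(-x\nu)$ first grows at $x=1$, and put $g=g'\ee(-\nu)$. Then $(g,\nu)$ is elementary. So each class in the sector $g'$ is congruent to $e^{t\cdot\nu}$ times a class in the sector $g$, of no larger degree. Repeat this. Each class of degree at most $k$ becomes a combination of classes in $M^\circ_{\le k}$, with coefficients $e^{t\cdot\nu}$ where $\theta\cdot\nu\ge0$.

The space $M^\circ_{\le k}$ is finite-dimensional. Let $(m_j)$ be a homogeneous basis of its intersection with $\ker\kappa$. By Lemma~\ref{l:kirwan}, each $m_j$ is a sum of classes $p_*\Att_\nu b$ of the same degree, with $\theta\cdot\nu<0$. We may take the pairs to be elementary. Lemma~\ref{l:rel} and the previous paragraph give
\[m_j\equiv\sum_lN_{jl}\,m_l\pmod{\mathbb K\otimes\op{im}s},\]
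where each $N_{jl}$ is a combination of exponentials $e^{t\cdot\nu}$ with $\theta\cdot\nu>0$. Along $t=-r\theta$ the determinant of $1-N$ tends to $1$. So $1-N$ is invertible over $\mathbb K$, and each $m_j$ is congruent to an element of $\mathbb K\otimes\op{im}s$.
\end{proof}

\subsection{The gauge transformation}

A tilde denotes analytic continuation along a given path.

\begin{proposition}\label{p:U}
Let $\cX_\pm$ be phases. There is a hypersurface $\Delta\subset\widehat G_\CC$, defined by a finite sum of exponentials, with the following property. For each path $\gamma$ in its complement from $\Omega_+$ to $\Omega_-$, there is a unique constant kernel $U_\gamma$ such that
\begin{equation}\label{e:U}
U_\gamma\,\widetilde I_+(a)=I_-(a)\qquad\text{for all }\cF\text{ and all }a\in M.
\end{equation}
It is invertible. The kernel $L_+$ continues meromorphically along $\gamma$, and neither $\Theta_\gamma:=L_-U_\gamma\widetilde L_+^{-1}$ nor its inverse raises degrees.
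\end{proposition}

\begin{proof}
Let $s$ be a splitting for $\cX_+$ and put $A_\pm=I_\pm s$. Apply Lemma~\ref{l:reduce} with $\cF=\sH_+$ and $a=\xi s$. By \eqref{e:der} there are kernels $\mathsf B_\xi$, with coefficients in $\mathbb K$, such that
\begin{equation}\label{e:pfaff}
\partial_\xi A_\pm=A_\pm\mathsf B_\xi .
\end{equation}
Let $\Delta$ contain their poles, and the poles obtained by exchanging the phases. The kernel $A_+$ is invertible on $\Omega_+$. So it continues along $\gamma$ as an invertible solution of \eqref{e:pfaff}, and $U_\gamma=A_-\widetilde A_+^{-1}$ is constant. Now \eqref{e:U} follows from $I_\pm(a)=A_\pm\bar a$, and taking $a=s$ gives uniqueness. The reversed path gives the inverse.

By Proposition~\ref{p:L}, $L_+$ and $P_+s$ continue meromorphically. Moreover $\Theta_\gamma=(P_-s)(\widetilde{P_+s})^{-1}$, and neither factor raises degrees. The claim for the inverse follows by symmetry.
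\end{proof}

\section{The toric case}\label{s:toric}

In this section $G=T$. We determine $U_\gamma$ for arbitrary paths, since the paths which arise from a nonabelian group need not be composites of toric wall crossings.

\subsection{GKZ systems}

Until Section~\ref{ss:tk} we take $T$ connected. Let $m=\dim D$, let $N$ be the cocharacter lattice of $D$, and let $v_i\in N$ be the images of the standard basis vectors. They generate $N$, and there is a linear form $\deg$ with $\deg v_i=1$. Let $R=R(D)$, with fraction field $\mathsf F$.

For a set $J$ of indices put $\TT_J=\{y\in\TT: y_j=1\text{ for }j\in J\}$. For a chamber $\theta$, let $\Xi_\theta$ be the union of the $\TT_J$ such that $(u_j)_{j\in J}$ is a basis of $\widehat T_\QQ$ whose cone contains $\theta$. Then $K_\theta:=K_\TT(V^{ss})$ is the ring of functions on $\Xi_\theta$, a finite free $R$-module. Line bundles are monomials $y^\lambda$. By localization \cite{CIJS}, the Euler characteristic $\chi(a)\in\mathsf F$ takes the following value at a general point $\ee(\beta)\in D$:
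\begin{equation}\label{e:chi}
\sum_J\ \sum_{y\in\TT_J,\ y\mapsto\ee(\beta)}\frac{a(y)}{|T\cap\TT_J|\prod_{i\notin J}(1-y_i^{-1})}.
\end{equation}
The Euler form $\chi(a,b)=\chi(a^\vee b)$ is nondegenerate over $\mathsf F$.

Lift $t$ to $\widehat\TT_\CC=\CC^n$ and let $\beta\in N_\CC$. For each $x\in\CC^n$ with $\sum x_iv_i=\beta$ and $\ee(x)\in\Xi_\theta$, regard the germ at $x$ of
\[e^{t\cdot u}\Big/\prod_i\Gamma(1+u_i)\]
as a germ at $\ee(x)$. The sum of these germs is the \emph{Gamma series} $\HH_\theta(t,\beta)$. It lies in the fiber of $K_\theta$ at $\ee(\beta)$. Clearly $\HH_\theta(t+2\pi\ii\lambda,\beta)=y^\lambda\HH_\theta(t,\beta)$.

We need two standard facts about the GKZ system with vectors $v_i$, parameter $\beta$ and variables $e^{t_i}$. Repeated vectors are handled by adding the corresponding variables. We enlarge $\Delta$ to contain the zeros of the principal $A$-determinant.

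\begin{itemize}
\item[(G1)] \cite{GKZ1,Ad,BH} The Gamma series converges for $t\in\Omega_\theta$ and solves the system. It continues along paths avoiding $\Delta$, holomorphically in $(t,\beta)$. For very general $\beta$, its values at the points $y$ form a basis of solutions.
\item[(G2)] \cite[\S\S2--3]{GKZ2} Let $f_t=\sum e^{t_i}\zeta^{v_i}$ on the torus $\op{Spec}\CC[N]$. The twisted homology groups $\Lambda_t=H_{m-1}(\{f_t=1\};R)$ form a local system of finitely generated $R$-modules off $\Delta$. For very general $\beta$, integration of $\zeta^{-\beta}\,d\log\zeta/df_t$ identifies $\Lambda_t\otimes_R\CC$ with the space of solutions. Over $\mathsf F$, homology equals locally finite homology, so it carries a flat nondegenerate sesquilinear intersection form.
\end{itemize}

Let $\beta$ be real and very general, with $-\beta$ inside the cone spanned by the $v_i$. Consider
\[\mathcal I(t,\beta)=\int_{\RR_{>0}^m}e^{-f_t(\zeta)}\zeta^{-\beta}\,d\log\zeta.\]
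Up to the factor $\Gamma(-\deg\beta)$, this is the integral over the positive part of $\{f_t=1\}$. It converges when all $|\op{Im}t_i|<\pi/2$. Translating $t$ by $\mu\in\widehat D_\CC$ multiplies it by $e^{\mu\cdot\beta}$. So it extends holomorphically to the tube where the image of $\op{Im}t/2\pi$ lies in the open zonotope
\[\mathsf Z:=\sum_i\big(-\tfrac14,\tfrac14\big)u_i\subset\widehat T_\RR.\]

\begin{lemma}\label{l:positive}
On the intersection of this tube with $\Omega_\theta$,
\[(-2\pi\ii)^{-m}e^{\pi\ii\deg\beta}\,\mathcal I=\chi(\HH_\theta).\]
\end{lemma}

\begin{proof}
The left side solves the system, so it equals $\sum_yk_y\HH_\theta(y)$ for constants $k_y$. The operator $e^{-t_i}\partial_{t_i}$ replaces $\beta$ by $\beta-v_i$, both in the left side and in $\HH_\theta$. So $k_y$ is unchanged when $\beta$ is translated by $N$ within its cone. Given $y\in\TT_J$, we may therefore assume $\beta=\sum x_iv_i$ with $\ee(x)=y$, where $x_j=0$ for $j\in J$ and $x_i<0$ otherwise.

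Write $\theta=\sum_{j\in J}\omega_ju_j$, put $t=-r\omega$, and let $r\to\infty$. By dominated convergence, $\mathcal I$ tends to $|T\cap\TT_J|^{-1}\prod_{i\notin J}\Gamma(-x_i)$. On the other side we have a series in $e^{-r}$ whose exponents are real, discrete and bounded below. The exponents from $J'\ne J$ are irrational. Those from $J$ are positive, except for the term indexed by $x$. So the limit is the constant term $k_y/\prod\Gamma(1+x_i)$. By \eqref{e:refl} at $1+x_i$, the number $k_y$ is the coefficient of $a(y)$ in \eqref{e:chi}.
\end{proof}

The solution $\chi(y^\lambda,\HH_\theta(t))=\chi(\HH_\theta(t-2\pi\ii\lambda))$ is obtained from $\chi(\HH_\theta)$ by monodromy. So it is the integral over a class in $\Lambda_t\otimes\mathsf F$, up to a factor depending only on $\beta$. By (G1) and (G2), sending $y^\lambda$ to this class defines an isomorphism
\begin{equation}\label{e:betti}
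K_\theta\otimes\mathsf F\cong\Lambda_t\otimes\mathsf F\qquad(t\in\Omega_\theta\setminus\Delta).
\end{equation}
Under it, line bundles act by monodromy. Parallel transport along a path $\gamma$ from $\Omega_+$ to $\Omega_-$ now gives an $\mathsf F$-linear isomorphism $\Phi_\gamma\colon K_+\otimes\mathsf F\to K_-\otimes\mathsf F$. It is characterized by
\begin{equation}\label{e:Phi}
\chi(a,\widetilde\HH_+)=\chi(\Phi_\gamma a,\HH_-).
\end{equation}

\subsection{Windows and integrality}\label{ss:win}

Suppose two chambers meet along a wall. Let $\nu$ be its primitive normal, positive on $\theta_+$, and put $\eta=\sum_{\nu_i>0}\nu_i$. For general $\delta\in\widehat T_\RR$, the condition
\begin{equation}\label{e:window}
|(\lambda-\delta)\cdot\nu|<\eta/2
\end{equation}
defines a \emph{window equivalence} $D^b(\cY_+)\to D^b(\cY_-)$ \cite{HHP,HL,BFK}. It matches the two restrictions of any complex on $[V/T]$ built from line bundles which satisfy \eqref{e:window}. These line bundles span $K_\pm$. The equivalence is an integral transform with an equivariant kernel supported on $\cY_+\times_{Y_0}\cY_-$ \cite[\S5]{CIJS}.

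The corresponding \emph{wall-crossing path} is $x\mapsto-r\theta_0+x\xi+2\pi\ii\delta$ for $|x|\le x_0$. Here $\theta_0$ is a general point of the wall, $\xi$ is real with $\xi\cdot\nu=1$, and $r\gg x_0\gg0$.

\begin{lemma}\label{l:window}
If $\op{Im}\gamma/2\pi$ stays in $\lambda+\mathsf Z$, then $\Phi_\gamma(y^\lambda)=y^\lambda$. For a wall-crossing path, $\Phi_\gamma$ is induced by the window equivalence.
\end{lemma}

\begin{proof}
In the first case $\mathcal I(t-2\pi\ii\lambda)$ is holomorphic along $\gamma$. Apply Lemma~\ref{l:positive} at both ends.

In the direction $\theta_0$, the leading part of the equation of $\Delta$ is a monomial times a function of $t\cdot\nu$. So we may move $\delta$ parallel to the wall without the path meeting $\Delta$. Since $\nu(\mathsf Z)=(-\eta/2,\eta/2)$, we can move $\delta$ into $\lambda+\mathsf Z$ for any $\lambda$ satisfying \eqref{e:window}.
\end{proof}

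\begin{lemma}\label{l:irred}
Let $\Bbbk$ be the fraction field of $R/p$ for a prime $p$, or $\CC$ via evaluation at $\ee(\beta)$ for a very general real $\beta$. Let $W_\theta\subset K_\theta\otimes\Bbbk$ be subspaces, one for each chamber. Suppose they are stable under line bundles and correspond under the window equivalences. Then they are all zero or all the whole space.
\end{lemma}

\begin{proof}
The ring $K_\theta\otimes\Bbbk$ is a product of fields. Its points are the sets $J$ in the first case, and the points $y$ over $\ee(\beta)$ in the second. Each $W_\theta$ is an ideal, so it is given by a set of points.

Consider a wall with general point $\theta_0$. Let $J'$ be a set of $\dim T-1$ indices whose weights span a cone containing $\theta_0$. Each component of $\TT_{J'}\otimes_R\Bbbk$ is a curve $\op{Spec}\Bbbk'[x^{\pm1}]$, with $x$ of $\nu$-weight one. The points of $\Xi_\pm$ on it are the zeros of
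\[e_\pm=\prod_{\pm\nu_i>0}(1-y_i).\]
These Laurent polynomials are coprime, and both have width $\eta>0$. The points on none of these curves are common to $\Xi_+$ and $\Xi_-$, and there the window map is the identity. On a curve, the window map lifts a class modulo $e_+$ to the span of $\eta$ consecutive monomials and reduces it modulo $e_-$.

Suppose $W_+$ contains the point given by an irreducible factor $e$ of $e_+$. Some monomial multiple of $e_+/e$ lies in the window, and it is a unit modulo $e_-$. So $W_-$ contains all the points of $\Xi_-$ on this curve. By symmetry, $W_+$ contains all those of $\Xi_+$.

The chambers in which a given point occurs fill a convex cone. Thus membership of a point does not depend on the chamber, and it is constant along each curve. It remains to see that the curves connect all points. In the first case this is the exchange property of bases. In the second, the points and curves give the one-skeleton of the cell decomposition of a compact torus by the hypersurfaces $y_i=1$, and this is connected.
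\end{proof}

\begin{proposition}\label{p:integral}
For every $\gamma$, the map $\Phi_\gamma$ preserves the Euler form, satisfies $\Phi_\gamma\widetilde\HH_+=\HH_-$, and sends $K_+$ into $K_-$.
\end{proposition}

\begin{proof}
Transport the intersection form by \eqref{e:betti}. By Lemma~\ref{l:window}, it is invariant under line bundles and window equivalences, as is the Euler form. By Lemma~\ref{l:irred} for $\Bbbk=\CC$ and Schur's lemma, the two forms differ by a scalar, the same in all chambers. So $\Phi_\gamma$ preserves $\chi$. Then \eqref{e:Phi} gives $\Phi_\gamma\widetilde\HH_+=\HH_-$, as an identity of meromorphic functions of $\beta$.

Fix any $\beta_0\in N_\CC$. We claim that the vectors $\HH_+(t,\beta)$, for varying $t$ and $\beta\in\beta_0+N$, span the fiber of $K_+$ at $\ee(\beta_0)$. A linear form which kills them kills each summand and its $t$-derivatives, by independence of exponentials. If all $\op{Re}x_i\ge0$, the summand indexed by $x$ is a unit at $\ee(x)$, and its derivatives span the local ring there. This proves the claim, and the same then holds for $\widetilde\HH_+$. By (G1), $\Phi_\gamma$ is regular at $\ee(\beta_0)$. So its matrix has entries in $R\otimes\QQ$.

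Let $p$ be a prime. Through \eqref{e:betti}, the homology $\Lambda_t$ gives a lattice in each $K_\theta\otimes\mathsf F$ over the discrete valuation ring $R_{(p)}$. Scale these by a common power of $p$, so that they lie in the modules $K_\theta\otimes R_{(p)}$ and do not all vanish modulo $p$. By Lemma~\ref{l:irred} and Nakayama's lemma, they equal these modules. So the entries of $\Phi_\gamma$ lie in $R_{(p)}$ for every $p$, and hence in $R$.
\end{proof}

\subsection{The toric kernel}\label{ss:tk}

We again allow $T$ to be disconnected. Recall that $V$ is \emph{quasi-symmetric} if the weights on each line through the origin of $\widehat T_\RR$ sum to zero.

\begin{theorem}\label{t:toric}
For $G=T$ we have $U_\gamma^\dagger U_\gamma=1$, and $U_\gamma=[\cP]$ for some $\cP\in K_0(\cY_+\times_{Y_0}\cY_-)$. Moreover:
\begin{enumerate}
\item for a wall-crossing path, $\cP$ may be taken to be the kernel of the window equivalence;
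\item if $V$ is quasi-symmetric, no character lies on the boundary of $\delta+\mathsf Z$, and $\op{Im}\gamma$ stays close to $2\pi\delta$, then $\cP$ may be taken to be the kernel of a composite of window equivalences whose windows contain all characters in $\delta+\mathsf Z$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Phi_\gamma$ and $\HH_\pm$ be defined by $T^0$. This changes neither $V^{ss}$ nor $K_\pm$. Work equivariantly for $D=\TT/T$. The substitution $y=g^{-1}\ee(u)$ on the sector $g$ identifies the completed cohomology of $I\cY_\pm$ with the formal functions on $\Xi_\pm$ along $T$. The map $\Psi$ is this identification followed by multiplication by $\widehat\Gamma$. On cohomology, $\Att_d$ is multiplication by the $u_i$ with $a_i(g_d)=0$ and $d_i<0$. Comparing terms, we find for any polynomial $q$ that
\[\Psi^{-1}I_\pm(t)\big(q(u)1_g\big)=q(\partial_t)\Big(e^{\sum t_ia_i(g)}\,\HH_\pm\big(t,\beta-\textstyle\sum a_i(g)v_i\big)\Big),\]
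expanded at $\beta=0$. By (G1) and Proposition~\ref{p:integral}, these values of $I_+$ continue along $\gamma$, and $\Psi\Phi_\gamma\Psi^{-1}$ takes them to the values of $I_-$.

Choose an equivariant splitting $s$ for $\cY_+$ and put $A_\pm=I_\pm s$. By Lemma~\ref{l:toric}(1), the kernels of a given degree form a linear subspace of a finite-dimensional space of operators. So $A_+$ continues along $\gamma$ as a kernel. It is invertible for general $t$, since this can be tested modulo the equivariant parameters. The kernel $U=A_-\widetilde A_+^{-1}$ acts as $\Psi\Phi_\gamma\Psi^{-1}$. By Lemma~\ref{l:toric} it is constant and of the form $[\cP]$.

The map $\Psi$ takes the Euler form to a constant multiple of $\langle e^{\pi\ii\Gr}a,b\rangle$ \cite[\S3]{CIJ}. Since $\Phi_\gamma$ preserves the Euler form, $U^\dagger U$ acts as the identity, so it equals $1$. Forgetting the $D$-action turns $U$ into $U_\gamma$.

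By Lemma~\ref{l:toric}(1), any equivariant class which induces $\Phi_\gamma$ can serve as $\cP$. So (1) follows from Lemma~\ref{l:window}. In (2), the line bundles with weights in $\delta+\mathsf Z$ span $K_\pm$ \cite{SV,HLS}. They are fixed by $\Phi_\gamma$, by Lemma~\ref{l:window}. They are also fixed by every window equivalence defined by a general point near $\delta$.
\end{proof}

\section{The correspondence between phases}\label{s:main}

\subsection{Comparison with the torus}

Let $\cX_\pm$ be phases for $G$. Small general perturbations of $\theta_\pm$ in $\widehat T_\QQ$ define toric phases $\cY_\pm$, which contain $[V_\pm^{ss}/T]$ as open substacks. We regard $\pr_\pm$ as maps from $\hh(I\cY_\pm)$ to $\hh(I\cX_\pm)$. The large radius regions of $\cY_\pm$ may be taken inside $\widehat\Omega_\pm$.

\begin{proposition}\label{p:compare}
After enlarging $\Delta$, each path $\gamma$ has a companion path $\gamma'$ for $T$ such that
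\[U_\gamma\circ\pr_+=\pr_-\circ\,U_{\gamma'}.\]
The imaginary part of $\gamma'$ can be kept arbitrarily close to that of $\gamma-2\pi\ii\varrho$.
\end{proposition}

\begin{proof}
Let $s'$ be a splitting for $\cY_+$, and let $A'_\pm$ be the toric kernels in \eqref{e:pfaff}. Take for $\cF$ the direct image of $\CC_{I\cY_+}$ on $X_0$. The functions $F_\pm(t)=\pr_\pm I^T(t)(s')$ are holomorphic on $\widehat\Omega_\pm$, and they equal $\pr_\pm A'_\pm$ on the toric regions.

By \eqref{e:pfaff}, the entries of $F_+$ solve an algebraic holonomic system on a torus covered by $\widehat T_\CC$. Kashiwara's theorem says that the holomorphic solutions of such a system form an algebraically constructible sheaf \cite[\S\S4.6--4.7]{HTT}. So they form a local system on $\widehat G_\CC-2\pi\ii\varrho$ outside a hypersurface, whose translate we add to $\Delta$. Then $F_+$ continues along $\gamma-2\pi\ii\varrho$ as a holomorphic function of all the variables of $\widehat T_\CC$.

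For a polynomial $q$, equation \eqref{e:der} gives $q(\partial_t)F_\pm=\pr_\pm I^T(qs')$. By Proposition~\ref{p:abel}, its restriction to $\widehat G_\CC-2\pi\ii\varrho$ is $I_\pm(a)$, where $a=p_*(e^{\pi\ii\mathsf n}qs')$ is the same for both signs. By \eqref{e:U}, the function $U_\gamma\widetilde F_+-F_-$ vanishes to infinite order along this subspace. So it vanishes identically.

Push $\gamma-2\pi\ii\varrho$ slightly off the toric hypersurface. Extend its ends inside $\widehat\Omega_\pm$ to the toric regions, with nearly constant imaginary part. Along the resulting path $\gamma'$,
\[U_\gamma\pr_+\widetilde A'_+=\pr_-A'_-=\pr_-U_{\gamma'}\widetilde A'_+.\]
Since $\widetilde A'_+$ is invertible, the claim follows.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{t:main}
Let $G\le GL(V)$ be any reductive group with $G^0\le SL(V)$, and let $\cX_\pm$ be phases. Let $\gamma$ be a path from $\Omega_+$ to $\Omega_-$ avoiding $\Delta$, and put $\Theta_\gamma(t,z)=z^{-\Gr}\Theta_\gamma(t)z^{\Gr}$. There is a class $\cP_\gamma\in K_0(\cX_+\times_{X_0}\cX_-)_\QQ$ such that, for every potential $w$:
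\begin{itemize}
\item $\Theta_\gamma$ and its inverse are meromorphic in $t$ and polynomial in $z$, and
\[\nabla^-\circ\Theta_\gamma=\Theta_\gamma\circ\widetilde\nabla^+;\]
\item for all $E\in K(\cX_+,w)$,
\[\Theta_\gamma\big(\widetilde\bs(E)\big)=\bs(\Phi_{\cP_\gamma}E);\]
\item $\Theta_\gamma^\dagger\Theta_\gamma=1$, so $\Theta_\gamma$ preserves the pairing when the critical loci are proper.
\end{itemize}
Under Assumption~\ref{a:center}, $\cP_\gamma$ can be chosen in $K_0(\cX_+\times_{X_0}\cX_-)$, and $\Theta_\gamma$ identifies the integral structures.
\end{theorem}

\begin{proof}[Proof under Assumption~\ref{a:center}]
The first point follows from Propositions~\ref{p:L} and~\ref{p:U}.

For the second we must show $U_\gamma=[\cP_\gamma]$. Pull back the structure sheaf of the diagonal to $\cX_+\times_{X_0}[V_+^{ss}/T]$, and extend it to a class $\mathcal R$ on $\cX_+\times_{X_0}\cY_+$. Then $\Ind\mathcal R$ is the class of the diagonal. Write $U_{\gamma'}=[\cP']$ as in Theorem~\ref{t:toric}, and put
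\[\cP_\gamma:=\Ind(\cP'\circ\mathcal R).\]
By \eqref{e:ind} and Proposition~\ref{p:compare},
\[[\cP_\gamma]=(2\pi\ii)^{-|\mathsf R|}\pr_-U_{\gamma'}[\mathcal R]=(2\pi\ii)^{-|\mathsf R|}\,U_\gamma\pr_+[\mathcal R]=U_\gamma.\]
The same holds for the reversed path, so the integral structures are identified.

For the third point, let $\iota$ be the natural map from direct image with proper support to direct image, along $Y_0\to X_0$. It commutes with $U_{\gamma'}$, which is defined over $Y_0$. We compute $\pr\circ\,\iota\circ\pr^\dagger$. The transpose of $p_*$ is pullback followed by the Thom class of the affine bundle with fiber $B^g/T$. The map $\iota$ turns this Thom class into the Euler class of the cotangent bundle of $G^g/B^g$. The factors $e^{\pm2\pi\ii\varrho}$ cancel. So do the signs, because
\[\mathsf n(g)+\mathsf n(g^{-1})+\dim G^g/B^g=|\mathsf R|.\]
Thus $g$ contributes the Euler characteristic of $G^g/B^g$. The sum over the $g\in T$ in one conjugacy class is the Euler characteristic $k$ of $G/B$. Hence $\pr\circ\,\iota\circ\pr^\dagger=k$ in both phases, and
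\[k\,U_\gamma U_\gamma^\dagger=(U_\gamma\pr_+)\,\iota\,(U_\gamma\pr_+)^\dagger=\pr_-\iota\,U_{\gamma'}U_{\gamma'}^\dagger\pr_-^\dagger=k.\]
Together with $L_\pm^\dagger L_\pm=1$, this gives $\Theta_\gamma^\dagger\Theta_\gamma=1$.
\end{proof}

\begin{theorem}\label{t:windows}
Under Assumption~\ref{a:center}, the following hold.
\begin{enumerate}
\item If $G$ is abelian and $\gamma$ is a wall-crossing path, then $\cP_\gamma$ may be taken to be the kernel of the window equivalence.
\item Let $V$ be quasi-symmetric. Let $\delta\in\widehat G_\RR$ be such that no character of $T$ lies on the boundary of $\delta-\varrho+\mathsf Z$, and let $\op{Im}\gamma$ stay close to $2\pi\delta$. Let $E$ be a matrix factorization on $[V/G]$ built from representations whose weights lie in $\delta-\varrho+\mathsf Z$. Then
\[\Theta_\gamma\big(\widetilde\bs(E|_{\cX_+})\big)=\bs(E|_{\cX_-}).\]
\end{enumerate}
\end{theorem}

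The condition in (2) is the one which defines the windows of \cite{SV,HLS}.

\begin{proof}
Part (1) is Theorem~\ref{t:toric}(1). For (2), Theorem~\ref{t:toric}(2) applies to $\gamma'$ with $\delta-\varrho$ in place of $\delta$. It gives $U_{\gamma'}\Psi(E|_{\cY_+})=\Psi(E|_{\cY_-})$. Apply $\pr_-$, and use Proposition~\ref{p:compare}, \eqref{e:ind} and $\Ind(E|_{\cY_\pm})=E|_{\cX_\pm}$.
\end{proof}

\subsection{Arbitrary reductive groups}\label{ss:disc}

\begin{proof}[Proof of Theorem~\ref{t:main} in general]
The definitions of $L$, $M$ and $I$ do not involve $T$. We replace $T$ by one subgroup for each component of $G$. Fix a maximal torus $H$ of $G^0$ and a Borel subgroup $B_0=HN_0$, with $N_0$ unipotent. For $c\in\pi_0(G)$ choose $n_c\in c$ of finite order which normalizes both. Put
\[T_c=\langle n_c\rangle H^{n_c},\qquad B_c=T_cN_0.\]
The group $T_c$ is diagonalizable. Call $g\in T_c$ \emph{primitive} if its image generates $\langle c\rangle$. By \cite[\S\S7--8]{St}, every element of finite order in $c$ is conjugate into $n_cT_c^0$. Moreover, for primitive $g$, the torus $T_c^0$ is maximal in $G^g$, and $G^g/B_c^g$ is a finite union of flag varieties.

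Let $\mathsf R$ be the list of weights of $T_c$ on $(\op{Lie}N_0)^\vee$. Besides the weights $\pm\mathsf R$, the representation $\op{Lie}G/\op{Lie}T_c$ now contains $\mathfrak m=\op{Lie}H/\op{Lie}T_c$. On $\mathfrak m$ the torus $T_c^0$ acts trivially, and primitive elements have no invariants. In Proposition~\ref{p:abel} its weights have $-1<l<0$, so they contribute nothing. To ages, Gamma classes and Todd classes, $\mathfrak m$ contributes constants on each primitive component of $T_c$. All toric operators above preserve these components.

Consequently Lemma~\ref{l:kirwan} and Propositions~\ref{p:abel}, \ref{p:L}, \ref{p:U} and~\ref{p:compare} hold with the same proofs, using the primitive sectors of the groups $T_c$. This gives the first point. The kernel $U_\gamma$ preserves the decomposition of $\sH_\pm$ by conjugacy classes of $\pi_0(G)$.

For the pairing, define $\pr^\dagger$ by transposing and changing the sign of $\varrho$. On the sector of $g\in n_cT_c^0$, the operator $\pr\circ\,\iota\circ\pr^\dagger$ is, up to a fixed sign, the number of cosets $xT_c$ such that $x^{-1}gT_c^0x$ is a primitive component of $T_c$. This number is positive and depends only on $c$. So the proof of the third point applies to each summand.

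It remains to define induction. The group $B'_c=T_cB_0$ has component group $\langle c\rangle$, and $G/B_c'$ is proper. The quotient $B'_c/B_c=H/H^{n_c}$ is a torus. Choose a smooth $B_c'$-equivariant toric compactification $\overline H$ of it. A generator of $\langle c\rangle$ fixes no nonzero cocharacter of this torus, so its lifts have no fixed points on the boundary. Let $e_c\in R(\langle c\rangle)_\QQ$ have character $1$ on generators and $0$ elsewhere. Define $\Ind_c$ by extending a class from $[V^{ss}/B_c]$ to $[(V^{ss}\times\overline H)/B'_c]$, multiplying by $e_c$, and pushing forward to $\cX$.

In Riemann--Roch only primitive sectors contribute, and the boundary does not. So \eqref{e:ind} holds for $\Ind_c$, up to the constants coming from $\mathfrak m$. These commute with $U_{\gamma'}$. On classes pulled back from $\cX$, the map $\Ind_c$ is multiplication by the representation of $\pi_0(G)$ induced from $e_c$. By Artin's induction theorem, a rational combination of these representations equals $1$. Let $\cP_\gamma$ be the same combination of the classes $\Ind_c(\cP'_c\circ\mathcal R_c)$. As before, $[\cP_\gamma]=U_\gamma$.
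\end{proof}

\subsection{LG/CY correspondences}

\begin{example}\label{ex:ci}
Let $f_1,\dots,f_r$ be quasi-homogeneous polynomials on $\CC^N$ which define a smooth complete intersection in a weighted projective stack. Suppose that the sum of their degrees is the sum of the weights. Let $G$ be generated by the grading torus and a finite diagonal group which scales each $f_k$. Put $V=\CC^N\oplus\CC^r$ and $w=\sum p_kf_k$.

One phase is geometric, with $\cZ=[(\{f=0\}\setminus0)/G]$. The other is a hybrid model, or a Landau--Ginzburg orbifold if $r=1$. By Theorems~\ref{t:QSD}, \ref{t:main} and~\ref{t:windows}, its $D$-module is an analytic continuation of the Gromov--Witten quantum $D$-module on all of $H^*_{\op{CR}}(\cZ)$, pulled back by the mirror map. The identification is induced by $j_*q^*(-\otimes\det E)$ followed by a window equivalence. For $r=1$ this functor is Orlov's equivalence as normalized in \cite{Sh}, up to a shift.
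\end{example}

\begin{example}
Let $f$ be a smooth cubic form on $\CC^6$ and let $S=\CC^2$. Take $G=GL(S)$, $V=\Hom(S,\CC^6)\oplus\op{Sym}^3S$ and $w(x,p)=f(x(p))$. This model, studied by Kemboi--Segal \cite{KS}, is neither abelian nor quasi-symmetric. One phase is geometric, and $\cZ$ is the variety of lines on the cubic fourfold. In the other, the critical locus lies in the open substack $[\CC^{12}/(\mu_3\wr S_2)]$, on which $w=f\oplus f$. Theorem~\ref{t:main} identifies the two quantum $D$-modules with their integral structures.
\end{example}

\begin{remark}\label{r:big}
The theorem of \cite{Sh} also carries formal variables dual to twisted sectors. For an abelian wall crossing they can be restored. Define $L_\pm$ by stable maps to $\cX_\pm$ with arbitrary further insertions. These are again equivariant kernels. The gauge transformation of \cite[Theorem~6.3]{CIJ} is built from them and from a window equivalence, so it is the action of a kernel. By Lemma~\ref{l:toric}(1), this kernel is polynomial in $z$. It acts on every state space $\cH(\cX_+,w)$, and on narrow classes it is the transformation used in \cite{Sh}.
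\end{remark}

\end{document}
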